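\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\id}{\operatorname{id}}

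\title{On the equivalence of selflessness and strict comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which tracial C*-algebras are selfless, that is, existentially embedded in their reduced free square. Robert showed that such algebras have strict comparison with respect to their trace. We prove the converse for every infinite-dimensional unital C*-algebra with a faithful trace, assuming neither separability, exactness, nor $\cZ$-stability. In particular, every II$_1$ factor is selfless as a C*-algebra, which solves a problem from Kunnawalkam Elayavalli's list. The proof lifts an existential embedding of von Neumann algebras to the norm ultrapower, and it allows amalgamation over a nuclear subalgebra. We finish with some applications to matrix models.
\end{abstract}
\maketitle

\section{Introduction}

To any two unital C*-algebras with distinguished states, free probability associates their \textbf{reduced free product}. Usually $A*A$ looks nothing like $A$. It can nevertheless happen that every finite configuration in $A*A$ can be imitated inside $A$, both in norm and in distribution, while the elements of the first copy of $A$ are kept fixed. In model-theoretic terms, the first factor embedding $A\hookrightarrow A*A$ is then \textbf{existential}. Robert \cite{Robert} calls an algebra $A\neq\bC$ with this property \textbf{selfless}.

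For tracial von Neumann algebras, the corresponding property holds for all II$_1$ factors. Indeed, as Goldbring and Pi observe in \cite[Subsection 4.3]{GP}, Popa's theorem on free independence in ultraproducts \cite{Popa95,Popa14} makes $\cM\hookrightarrow\cM*\cN$ existential whenever $\cN$ embeds into a tracial ultrapower of the II$_1$ factor $\cM$. They use embeddings of this kind to compare the $\forall\exists$-theories of free group factors. For the operator norm there are obstructions, as the following part of \cite[Theorem 3.1]{Robert} shows.

\begin{thm}[Robert]\label{robert}
Suppose that $(A,\rho)$ is selfless and $\rho$ is faithful. Then $A$ is simple, and the following hold.
\begin{enumerate}
\item If $\rho$ is not a trace, then $A$ is purely infinite.
\item If $\rho$ is a trace, then $A$ has stable rank one and strict comparison with respect to $\rho$.
\end{enumerate}
\end{thm}

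Ozawa \cite{Ozawa} proved that simple purely infinite algebras are selfless with respect to any state. This paper concerns the converse in the tracial case:

\begin{question}\label{mainquestion}
Is every infinite-dimensional unital C*-algebra with strict comparison with respect to a faithful trace selfless?
\end{question}

We mention two reasons for asking this. First, selflessness has become a principal way of proving strict comparison. This is how Amrutam, Gao, Kunnawalkam Elayavalli, and Patchell \cite{AGKP} established strict comparison for $C^*_r(\F_n)$, which in turn led to the solution of the C*-algebraic Tarski problem \cite{KS}. Question \ref{mainquestion} asks whether this method proves anything stronger than its intended conclusion.

Second, selflessness is often viewed as a free counterpart of $\cZ$-stability. Matui and Sato \cite{MS} proved that strict comparison implies $\cZ$-stability for simple, separable, unital, infinite-dimensional, nuclear algebras with a unique trace. Without nuclearity this fails, for instance for $C^*_r(\F_2)$, and Question \ref{mainquestion} asks whether the free counterpart survives.

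The best general answer that we know of is also due to Ozawa \cite{Ozawa}. Extending results of Robert, he obtained selflessness in the simple, $\cZ$-stable, uniquely tracial case. By the theorem of Matui and Sato, this covers separable nuclear algebras. It does not cover any II$_1$ factor, since these are never $\cZ$-stable \cite{Ghasemi}. Whether every separable II$_1$ factor is selfless as a C*-algebra is Problem 47 in \cite{KE}, where it is reported as known for ultraproduct factors and for certain other examples.

We answer Question \ref{mainquestion} in full.

\begin{main}\label{mainA}
Let $A$ be an infinite-dimensional unital C*-algebra with a faithful tracial state $\tau$. Then $(A,\tau)$ is selfless if and only if $A$ has strict comparison with respect to $\tau$.
\end{main}

\begin{main}\label{mainB}
Every II$_1$ factor is selfless as a C*-algebra.
\end{main}

Existential embeddings into reduced \emph{amalgamated} free products have recently been studied in \cite{GJKPR} and \cite{KP}. Our argument applies to these as well, and the new implication in Theorem \ref{mainA} is the case $B=\bC$ of the following result.

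\begin{main}\label{mainC}
Let $A$ be an infinite-dimensional unital C*-algebra with strict comparison with respect to a faithful tracial state $\tau$. Let $B\subseteq A$ be a separable nuclear unital subalgebra that is the range of a $\tau$-preserving conditional expectation. Then the embeddings
$$A\hookrightarrow A*_B(B\otimes C[-2,2])\qquad\text{and}\qquad A\hookrightarrow A*_BA$$
are existential, where $[-2,2]$ carries the semicircle law.
\end{main}

We begin, as in \cite{GP}, by using Popa's theorem to place the free product inside the tracial ultrapower. This gives a semicircular element that is free from $A$. An arbitrary lift $x$ of it to the norm ultrapower has the right moments, but polynomials in $A$ and $x$ may have the wrong norms. All of the errors are supported by a positive contraction $e$ of trace zero that commutes with $A$ and $x$. We replace $x$ by
$$(1-e)^{1/2}x+v+v^*,$$
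where $v$ is supplied by strict comparison and carries the support of $e$ to vacuum vectors for the free product. On a larger Hilbert space, this element becomes $T+T^*$ for an operator $T$ satisfying the relations of a Toeplitz--Pimsner algebra. These relations force all of the norms to be correct.

Several ingredients are borrowed. The use of the universal property of Toeplitz--Pimsner algebras to prove selflessness is due to Ozawa \cite{Ozawa}. Repairing an error of trace zero by means of excision and strict comparison is the method of Matui and Sato \cite{MS}. The element $e$ comes from Kirchberg and R\o rdam \cite{KR}, and the formulation as a lifting problem follows Schafhauser \cite{Schafhauser}. Our formula for $T$ resembles the homotopy in Pimsner's computation of the $KK$-theory of Toeplitz algebras \cite{Pimsner}, with $e$ in place of the parameter. The new step is Proposition \ref{correction}, which connects these ingredients without any approximation property of $A$.

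The paper is organized as follows. Section 2 collects background material. In Section 3 we prove a lifting theorem for free semicircular elements, and in Section 4 we combine it with Popa's theorem to deduce the three theorems above. Section 5 contains applications to matrix ultraproducts and a comment on the nuclearity assumption.

\section{Preliminaries}

Apart from ideals, all C*-algebras, subalgebras, homomorphisms, and representations are unital. A \textbf{trace} is a tracial state, and an \textbf{embedding} is an injective state-preserving $*$-homomorphism. We fix a nonprincipal ultrafilter $\cU$ on $\bN$. The closed linear span of a set $X$ of vectors is denoted $[X]$.

\subsection{Ultraproducts and existential embeddings}

We work in the language of C*-algebras with a predicate for the state; see \cite{MTofCstar} for background. Given C*-algebras with traces $(A_n,\tau_n)$, we write $\prod_\cU A_n$ for their \emph{norm} ultraproduct, equipped with the trace $\tau:=\lim_\cU\tau_n$. The norm ultrapower of $A$ is $A^\cU$.

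These ultraproducts are countably saturated. We only need the following special case, to which we refer as \textbf{saturation}. Consider countably many conditions $P(y)=0$ or $\tau(P(y))=0$, where each $P$ is a $*$-polynomial with coefficients in $\prod_\cU A_n$. If every finite set of them can be satisfied arbitrarily well in a fixed ball, then a single element of that ball satisfies all of them.

\begin{defn}
An inclusion $(A,\rho)\subseteq(C,\rho)$ is \textbf{existential} if
$$\big(\inf_{\vec y}\varphi(\vec a,\vec y)\big)^A=\big(\inf_{\vec y}\varphi(\vec a,\vec y)\big)^C$$
for every quantifier-free formula $\varphi$ and every tuple $\vec a$ from $A$, the infima being taken over unit balls. The pair $(A,\rho)$ is \textbf{selfless} if $A\neq\bC$, the GNS representation of $\rho$ is faithful, and the first factor embedding of $(A,\rho)$ into the reduced free product $(A,\rho)*(A,\rho)$ is existential.
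\end{defn}

If $A\subseteq C$ is existential, then so is $A\subseteq C'$ for every intermediate algebra $C'$. The following test is immediate from \L o\'s' theorem.

\begin{lem}\label{test}
Suppose that, for all finite tuples $\vec a$ from $A$ and $\vec c$ from $C$, some subalgebra of $C$ containing $\vec a$ and $\vec c$ has an embedding into $A^\cU$ sending $\vec a$ to its diagonal image. Then $A\subseteq C$ is existential.
\end{lem}

\subsection{Strict comparison}

For positive $a,b\in M_k(A)$, write $a\precsim b$ if $a$ is a norm limit of elements $z^*bz$ with $z\in M_k(A)$. For a trace $\tau$, set $d_\tau(a):=\lim_m(\operatorname{Tr}\otimes\tau)(a^{1/m})$.

\begin{defn}
$A$ has \textbf{strict comparison with respect to $\tau$} if $d_\tau(a)<d_\tau(b)$ implies $a\precsim b$, for all $k$ and all positive $a,b\in M_k(A)$.
\end{defn}

We include the proof of a standard observation.

\begin{lem}\label{factor}
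If $A$ has strict comparison with respect to $\tau$, then $\tau$ is the only trace on $A$. In particular, $\pi_\tau(A)''$ is a factor.
\end{lem}

\begin{proof}
Let $\sigma$ be a trace and let $a\in A_+$. If $d_\tau(a)<k/m$, then $a^{\oplus m}\precsim 1^{\oplus k}$, so $d_\sigma(a)\leq k/m$. Thus $d_\sigma\leq d_\tau$ on $A_+$. Since $\sigma(a)=\int_0^\infty d_\sigma((a-t)_+)\,dt$, and likewise for $\tau$, we get $\sigma\leq\tau$. Both are states, whence $\sigma=\tau$.
\end{proof}

\begin{conv}\label{setting}
From now on, $(A_n,\tau_n)$ is a sequence of C*-algebras with faithful traces such that $A_n$ has strict comparison with respect to $\tau_n$ and $\dim A_n\to\infty$ (infinite dimensions are allowed). We set
$$\cA:=\prod_\cU A_n,\qquad J:=\{y\in\cA:\tau(y^*y)=0\},\qquad \cM:=\cA/J,$$
and let $q:\cA\to\cM$ be the quotient map.
\end{conv}

By Kaplansky's density theorem and Lemma \ref{factor}, $\cM$ is the tracial ultraproduct of the finite factors $\pi_{\tau_n}(A_n)''$. It is therefore a II$_1$ factor. The two examples to keep in mind are a constant sequence and a sequence of matrix algebras.

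The next lemma is the $\sigma$-ideal property of $J$ from \cite{KR}.

\begin{lem}\label{sigmaideal}
For every separable subalgebra $D\subseteq\cA$, there is a positive contraction $e\in J$ that commutes with $D$ and satisfies $(1-e)(D\cap J)=0$.
\end{lem}

\begin{proof}
The members of an approximate unit of $D\cap J$ that is quasicentral in $D$ have trace zero, and they satisfy any finitely many of the other requirements arbitrarily well. Write $e=y^*y$ and apply saturation, using countable dense subsets of $D$ and $D\cap J$.
\end{proof}

\subsection{Reduced free products and Toeplitz algebras}

By an \textbf{expected pair} $(A,B)$ we mean a C*-algebra $A$ with a faithful trace $\tau$, together with a subalgebra $B$ that is the range of a $\tau$-preserving conditional expectation $E$.

Let $(A_1,B)$ and $(A_2,B)$ be expected pairs whose traces agree on $B$. Their reduced amalgamated free product $A_1*_BA_2$ is characterized as follows; see \cite[Section 4.7]{BO}. It is generated by copies of $A_1$ and $A_2$ sharing $B$, and it has a faithful conditional expectation $F$ onto $B$ that extends $E_1$ and $E_2$ and vanishes on all alternating products of elements of $\ker E_1$ and $\ker E_2$. It carries the faithful trace $\tau\circ F$. (In general one only asks that the GNS representation of $F$ be faithful. Here this is equivalent to faithfulness of $F$, since $\tau\circ F$ is a trace and $\tau$ is faithful on $B$.)

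Let $\mu$ be the semicircle law on $[-2,2]$. For an expected pair $(A,B)$, set
$$\cS(A,B):=A*_B(B\otimes C[-2,2]),$$
where the second factor has the expectation $\id\otimes\mu$. This algebra is generated by $A$ and the identity function $s\in C[-2,2]$.

The continuous function $g(t):=\exp(2\pi i\,\mu([-2,t]))$ pushes $\mu$ forward to Haar measure on the circle. Hence $u:=g(s)$ is a unitary that commutes with $B$ and satisfies $F(u^k)=0$ for $k\neq0$. The characterization above then gives
\begin{equation}\label{double}
A*_BA\cong C^*(A,uAu^*)\subseteq\cS(A,B),
\end{equation}
with the first factor corresponding to $A$.

\begin{fact}[\cite{Pimsner}, \cite{Shlyakhtenko}; see {\cite[Sections 4.6 and 4.8]{BO}}]\label{toeplitz}
For every expected pair $(A,B)$, there is a C*-algebra $\cT\supseteq\cS(A,B)$, generated by $A$ and an element $\ell$, with the following properties:
\begin{enumerate}
\item $s=\ell+\ell^*$, and $\ell^*a\ell=E(a)$ for all $a\in A$.
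\item $F$ extends to a conditional expectation $F:\cT\to B$ satisfying $F(a^*\ell\ell^*a)=0$ for all $a\in A$.
\item If $\pi:A\to\cB(H)$ is a representation and $T\in\cB(H)$ satisfies $T^*\pi(a)T=\pi(E(a))$ for all $a\in A$, then $\pi$ extends to a representation of $\cT$ sending $\ell$ to $T$.
\end{enumerate}
\end{fact}

Here $\cT$ is the Toeplitz--Pimsner algebra of the correspondence $L^2(A,E)\otimes_BA$, the element $\ell$ is creation by $1\otimes1$, and (3) is its universal property. This algebra is also the reduced free product over $B$ of $A$ and $B\otimes C^*(\ell)$, where $\ell$ is the unilateral shift with its vacuum state. The vacuum is cyclic for the semicircular element $\ell+\ell^*$, so this free product acts on the same Hilbert module as $\cS(A,B)$. This accounts for the inclusion $\cS(A,B)\subseteq\cT$ and for (2).

\section{Lifting free semicircular elements}

In this section, we show that a semicircular element of $\cM$ that is free from a subalgebra of $\cA$ has a lift that is free in the C*-algebraic sense. We first explain how to correct a lift given a suitable element $v$, and then use strict comparison to find $v$.

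\subsection{Correcting a lift}

Fix an expected pair $(A,B)$, write $\cS:=\cS(A,B)$, and let $\cT$ be as in Fact \ref{toeplitz}.

\begin{lem}\label{vacuum}
Let $\theta:B\to\cB(H)$ be completely positive. Let $\pi:\cS\to\cB(K)$ and $v:H\to K$ form a minimal Stinespring dilation of $\theta\circ F|_\cS$, that is,
$$v^*\pi(y)v=\theta(F(y))\quad(y\in\cS),\qquad K=[\pi(\cS)vH].$$
Then $\pi$ extends to a representation of $\cT$ on the same space $K$ such that $\pi(\ell^*a)v=0$ for all $a\in A$.
\end{lem}

\begin{proof}
Let $(\hat\pi,\hat K,\hat v)$ be a minimal Stinespring dilation of $\theta\circ F$ on all of $\cT$. By Fact \ref{toeplitz}(2), $\hat\pi(\ell^*a)\hat v=0$ for all $a\in A$. Minimal dilations are unique up to unitary equivalence, so it suffices to show that $\hat K=[\hat\pi(\cS)\hat vH]$.

Let $K_m$ be the closed span of the vectors $\hat\pi(a_0\ell a_1\cdots\ell a_j)\hat v\xi$ with $0\leq j\leq m$, $a_i\in A$, and $\xi\in H$. Set $K_{-1}:=0$. The relations $\ell^*a\ell=E(a)$ and $\hat\pi(\ell^*a)\hat v=0$ give
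$$\hat\pi(A)K_m\subseteq K_m,\qquad\hat\pi(\ell)K_m\subseteq K_{m+1},\qquad\hat\pi(\ell^*)K_m\subseteq K_{m-1}.$$
By minimality, $\bigcup_mK_m$ is dense in $\hat K$. Since $a\ell=as-a\ell^*$, the space $K_{m+1}$ lies in the closed span of $K_m$ and $\hat\pi(As)K_m$. By induction, every $K_m$ is contained in $[\hat\pi(\cS)\hat vH]$.
\end{proof}

\begin{prop}\label{correction}
Suppose that $A\subseteq\cB(H)$, that $x\in\cB(H)$ is self-adjoint, and that $D:=C^*(A,x)$ admits a homomorphism $\kappa:D\to\cS$ with $\kappa|_A=\id$ and $\kappa(x)=s$. Suppose further that $e,v\in\cB(H)$ satisfy:
\begin{enumerate}
\item $e$ is a positive contraction commuting with $D$, and $(1-e)\ker\kappa=0$;
\item $ev=0$, and $v^*dv=F(\kappa(d))e$ for all $d\in D$.
\end{enumerate}
Then there is a homomorphism $\sigma:\cS\to\cB(H)$ with $\sigma|_A=\id$ and
$$\sigma(s)=(1-e)^{1/2}x+v+v^*.$$
\end{prop}

\begin{proof}
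Set $H_0:=\ker(1-e)$. Its orthogonal complement $[(1-e)H]$ reduces $D$ and is annihilated by $\ker\kappa$. As $\kappa$ is surjective, there is a representation $\pi$ of $\cS$ on $H_0^\perp$ given by $\pi(\kappa(d))=d|_{H_0^\perp}$, and it commutes with $e$.

Set $K:=[DvH]$. Since $ev=0$ and $e$ commutes with $D$, we have $K\subseteq\ker e\subseteq H_0^\perp$. With $L:=H_0^\perp\ominus K$, we obtain a decomposition
$$H=H_0\oplus K\oplus L$$
into subspaces that reduce both $D$ and $e$. We now construct three representations.

\begin{itemize}
\item The map $\theta(b):=be$ is completely positive on $B$. By (2), $\pi|_K$ and $v$ form a minimal Stinespring dilation of $\theta\circ F|_\cS$. Let $\pi_K$ be the extension of $\pi|_K$ to $\cT$ given by Lemma \ref{vacuum}.

\item On $L$, the operator $e$ and the representation $\pi$ define a representation of $C[0,1]\otimes\cS$ in which the identity function $\iota\in C[0,1]$ acts as $e$. A representation of a subalgebra can always be extended after enlarging the Hilbert space \cite[2.10.2]{Dixmier}. Thus there is a representation $\pi_L$ of $C[0,1]\otimes\cT$ on some $L\oplus L'$ such that $L$ reduces $\pi_L(C[0,1]\otimes\cS)$ and carries the original representation.

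\item The map $\theta'(b):=\pi_L(\iota\otimes b)|_{L'}$ is completely positive on $B$. Take a minimal Stinespring dilation of $\theta'\circ F|_\cS$, on a new space $K'$ and with operator $v':L'\to K'$. Let $\pi_{K'}$ be its extension to $\cT$ given by Lemma \ref{vacuum}.
\end{itemize}

On the Hilbert space
$$\tilde H:=H_0\oplus K\oplus(L\oplus L')\oplus K'=H\oplus L'\oplus K',$$
define a representation $\tilde\pi$ of $A$ and operators $\lambda$ and $\tilde e$ by
\begin{align*}
\tilde\pi(a)&:=a|_{H_0}\oplus\pi_K(a)\oplus\pi_L(1\otimes a)\oplus\pi_{K'}(a),\\
\lambda&:=0\oplus\pi_K(\ell)\oplus\pi_L(1\otimes\ell)\oplus\pi_{K'}(\ell),\\
\tilde e&:=1\oplus0\oplus\pi_L(\iota\otimes1)\oplus0.
\end{align*}
Let $\tilde v$ be the operator that equals $v$ on $H$, equals $v'$ on $L'$, and vanishes on $K'$. Note that $\tilde e$ commutes with $\lambda$ and with $\tilde\pi(A)$, and that $\tilde\pi(a)$ and $\tilde e$ restrict to $a$ and $e$ on $H$. We claim that, for all $a\in A$,
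\begin{align}
(1-\tilde e)\lambda^*\tilde\pi(a)\lambda&=(1-\tilde e)\tilde\pi(E(a)),\label{rel1}\\
\lambda^*\tilde\pi(a)\tilde v&=0,\label{rel2}\\
\tilde v^*\tilde\pi(a)\tilde v&=\tilde e\,\tilde\pi(E(a)).\label{rel3}
\end{align}
Both sides of \eqref{rel1} vanish on $H_0$, and on the other summands it follows from $\ell^*a\ell=E(a)$. Equation \eqref{rel2} is the conclusion of Lemma \ref{vacuum} for $\pi_K$ and $\pi_{K'}$. For \eqref{rel3}, the ranges of $v$ and $v'$ lie in the orthogonal $\tilde\pi(A)$-invariant subspaces $K$ and $K'$. Relative to $H\oplus L'\oplus K'$, the left side is therefore $\theta(E(a))\oplus\theta'(E(a))\oplus0$, which equals the right side.

Now set
$$T:=\lambda(1-\tilde e)^{1/2}+\tilde v.$$
By \eqref{rel2} and its adjoint, the cross terms in $T^*\tilde\pi(a)T$ vanish. Hence \eqref{rel1} and \eqref{rel3} give
$$T^*\tilde\pi(a)T=(1-\tilde e)\tilde\pi(E(a))+\tilde e\,\tilde\pi(E(a))=\tilde\pi(E(a)).$$
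By Fact \ref{toeplitz}(3), $\tilde\pi$ extends to a representation of $\cT$ with
$$\tilde\pi(s)=T+T^*=(1-\tilde e)^{1/2}(\lambda+\lambda^*)+\tilde v+\tilde v^*.$$

It remains to restrict to $H$. The operator $\lambda+\lambda^*$ leaves each of $H_0$, $K$, and $L$ invariant and agrees with $x$ on $K\oplus L$, while $(1-e)^{1/2}$ vanishes on $H_0$. Moreover, $H$ reduces $\tilde v$, and $\tilde v|_H=v$. Consequently $H$ reduces $\tilde\pi(s)$, and
$$\tilde\pi(s)|_H=(1-e)^{1/2}x+v+v^*.$$
Since $H$ also reduces $\tilde\pi(A)$, we may take $\sigma(y):=\tilde\pi(y)|_H$ for $y\in\cS$.
\end{proof}

\subsection{Applying strict comparison}

We return to the setting of Convention \ref{setting}. The following lemma says that an element of trace zero can be moved underneath any nonzero projection of $\cM$. Apart from Lemma \ref{factor}, it is the only place where strict comparison is used.

\begin{lem}\label{move}
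Let $p\in\cM$ be a nonzero projection and let $X\subseteq\cA$ be a finite set such that $q(y)p=0$ for all $y\in X$. Then for every positive contraction $e\in J$, there is $r\in\cA$ with $r^*r=e$ and $yr=0$ for all $y\in X$.
\end{lem}

\begin{proof}
Set $c:=\sum_{y\in X}y^*y$, so that $q(c)p=0$. Represent $c$ by a bounded sequence $(c_n)$ of positive elements and $e$ by a sequence $(e_n)$ of positive contractions. Fix $\delta\in(0,1)$ and let $f(t):=\max(0,1-t/\delta)$. Then $f(q(c))p=p$, whence $\tau(f(c))\geq\tau(p)>0$. We also have
$$d_{\tau_n}((e_n-\delta)_+)\leq\tau_n(e_n)/\delta\qquad\text{and}\qquad d_{\tau_n}(f(c_n))\geq\tau_n(f(c_n)).$$
As $\tau(e)=0$, strict comparison yields $(e_n-\delta)_+\precsim f(c_n)$ for $\cU$-almost all $n$. For such $n$, choose $z_n\in A_n$ with $\|z_n^*f(c_n)z_n-(e_n-\delta)_+\|<\delta$ and set $r_n:=f(c_n)^{1/2}z_n$. Then $\|r_n^*r_n-e_n\|\leq2\delta$ and $\|r_n\|\leq2$. Since $f$ vanishes on $[\delta,\infty)$, we have $c_nr_n=\min(c_n,\delta)r_n$, so $\|c_nr_n\|\leq2\delta$.

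As $\delta$ was arbitrary, saturation gives $r\in\cA$ with $r^*r=e$ and $cr=0$. Then $\sum_{y\in X}(yr)^*(yr)=r^*cr=0$, as required.
\end{proof}

We will choose $p$ using two classical results.

\begin{fact}\label{states}
Let $C$ be a C*-algebra.
\begin{enumerate}
\item \textup{(Glimm's lemma \cite[11.2.1]{Dixmier})} If $C\subseteq\cB(H)$ contains no nonzero compact operator, then every state of $C$ is a weak* limit of vector states.
\item \textup{(Excision \cite[Proposition 2.2]{AAP})} If $\phi$ is a pure state of $C$, $Y\subseteq C$ is finite, and $\delta>0$, then there is a positive $h\in C$ of norm one with $\|hyh-\phi(y)h^2\|<\delta$ for all $y\in Y$.
\end{enumerate}
\end{fact}

\begin{lem}\label{excise}
Let $C\subseteq\cM$ be a C*-subalgebra and let $\psi=(\psi_{ij}):C\to M_N(\bC)$ be completely positive. For every finite $Y\subseteq C$ and $\delta>0$, there are a nonzero projection $p\in\cM$ and elements $w_1,\ldots,w_N\in\cM$ such that
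$$\|pw_i^*yw_jp-\psi_{ij}(y)p\|<\delta\qquad(y\in Y,\ 1\leq i,j\leq N).$$
\end{lem}

\begin{proof}
Let $\phi$ be a pure state of the C*-algebra $\cM$, with GNS triple $(\pi,H,\xi)$. A II$_1$ factor is a simple, unital, infinite-dimensional C*-algebra, so $\pi$ is faithful and its image contains no nonzero compact operator.

The functional $(y_{ij})\mapsto\sum_{i,j}\psi_{ij}(y_{ij})$ on $M_N(C)$ is positive, because $\psi$ is completely positive. Apply Glimm's lemma to $M_N(C)\subseteq\cB(H^N)$ and test on matrices with a single nonzero entry. This gives $\xi_1,\ldots,\xi_N\in H$ with $|\langle\pi(y)\xi_j,\xi_i\rangle-\psi_{ij}(y)|<\delta/2$ for all $y\in Y$ and all $i,j$. As $\xi$ is cyclic, we may assume that $\xi_i=\pi(w_i)\xi$ with $w_i\in\cM$. Thus
$$|\phi(w_i^*yw_j)-\psi_{ij}(y)|<\delta/2.$$

Let $h$ excise $\phi$ to within $\delta/8$ on the elements $z=w_i^*yw_j$, and let $p$ be the spectral projection of $h$ for $[1/2,1]$. Then $p\neq0$, and $p=kh=hk$ for some $k\in\cM$ of norm at most $2$. Hence $\|pzp-\phi(z)p\|<\delta/2$ for each of these $z$, and the lemma follows.
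\end{proof}

\begin{prop}\label{findv}
Let $D\subseteq\cA$ be a separable subalgebra, let $B\subseteq\cA$ be a nuclear subalgebra, and let $\Phi:q(D)\to B$ be unital and completely positive. If $e\in J$ is a positive contraction commuting with $B$, then there is $v\in J$ such that
$$ev=0\qquad\text{and}\qquad v^*dv=\Phi(q(d))e\quad\text{for all }d\in D.$$
\end{prop}

\begin{proof}
Fix $\epsilon\in(0,1)$ and a finite set $Y\subseteq D$ containing $1$. We first find a completely positive map $\psi:q(D)\to M_N(\bC)$ and $b_1,\ldots,b_N\in B$ with
\begin{equation}\label{nuclear}
\Big\|\sum_{i,j}\psi_{ij}(q(d))\,b_i^*b_j-\Phi(q(d))\Big\|<\epsilon\qquad(d\in Y).
\end{equation}
When $B=\bC$, take $N=1$, $\psi=\Phi$, and $b_1=1$. In general, nuclearity gives completely positive maps $\alpha:q(D)\to M_k(\bC)$ and $\beta:M_k(\bC)\to B$ such that $\beta\circ\alpha$ is within $\epsilon$ of $\Phi$ on $q(Y)$. The images of the matrix units under $\beta$ form a positive element of $M_k(B)$, so its $(i,j)$ entry can be written as $\sum_{m=1}^kb_{mi}^*b_{mj}$. We then take $N=k^2$, the map $\psi=1_k\otimes\alpha$, and the elements $b_{mi}$.

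Choose $\delta>0$ with $\delta(\sum_i\|b_i\|)^2\leq\epsilon$. By Lemma \ref{excise}, there are a nonzero projection $p\in\cM$ and $w_1,\ldots,w_N\in\cA$ such that the elements
$$z_{ij}^d:=w_i^*dw_j-\psi_{ij}(q(d))1\qquad(d\in Y)$$
satisfy $\|p\,q(z^d_{ij})\,p\|<\delta$. Let $h\in\cA$ be a self-adjoint lift of $p$, and let $c^d_{ij}\in\cA$ be a lift of $p\,q(z^d_{ij})\,p$ of norm less than $\delta$. Let $X$ consist of $1-h$, the elements $ew_i$, and the elements $hz^d_{ij}h-c^d_{ij}$. All but the first of these belong to $J$, so $q(y)p=0$ for every $y\in X$. Lemma \ref{move} now provides $r\in\cA$ with
$$r^*r=e,\qquad hr=r,\qquad ew_ir=0,\qquad r^*z^d_{ij}r=r^*hz^d_{ij}hr=r^*c^d_{ij}r.$$
In particular, $\|r^*w_i^*dw_jr-\psi_{ij}(q(d))e\|\leq\delta$ for $d\in Y$.

Set $v_0:=\sum_iw_irb_i$. Then $ev_0=0$. Since $e$ commutes with each $b_i$, the last estimate and \eqref{nuclear} give
$$\|v_0^*dv_0-\Phi(q(d))e\|\leq2\epsilon\qquad(d\in Y).$$
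Taking $d=1$ shows that $\|v_0\|\leq2$, independently of $Y$ and $\epsilon$. As $D$ is separable, saturation yields an exact solution $v$. Finally, $v^*v=e$, whence $v\in J$.
\end{proof}

\subsection{The lifting theorem}

\begin{thm}\label{lifting}
Let $A\subseteq\cA$ be a separable subalgebra on which $\tau$ is faithful, and suppose that $(A,B)$ is an expected pair with $B$ nuclear. Then for every embedding $j:\cS(A,B)\to\cM$ with $j|_A=q|_A$, there is an embedding $\sigma:\cS(A,B)\to\cA$ with $\sigma|_A=\id$ and $q\circ\sigma=j$.
\end{thm}

\begin{proof}
Let $x\in\cA$ be a self-adjoint lift of $j(s)$ and set $D:=C^*(A,x)$. Then $q(D)$ is the image of $j$. The homomorphism $\kappa:=j^{-1}\circ q|_D$ fixes $A$, sends $x$ to $s$, and has kernel $D\cap J$. Take $e\in J$ from Lemma \ref{sigmaideal}, and then take $v\in J$ from Proposition \ref{findv} with $\Phi:=F\circ j^{-1}$.

Representing $\cA$ faithfully on a Hilbert space, we are in the situation of Proposition \ref{correction}. The resulting homomorphism $\sigma$ takes values in $\cA$, since it does so on the generators. As $e,v\in J$, we have $q(\sigma(s))=q(x)=j(s)$, whence $q\circ\sigma=j$. It follows that $\sigma$ is injective and trace-preserving.
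\end{proof}

\section{Existential embeddings into reduced free products}

In this section, we produce the embedding $j$ required by Theorem \ref{lifting} and deduce the results stated in the introduction.

\subsection{Applying Popa's theorem}

The following is the main theorem of \cite{Popa14}, applied to the subalgebra $\cP'\cap\cM$, together with the identity $(\cP'\cap\cM)'\cap\cM=\cP$ from \cite[Theorem 2.1]{Popa14}. It holds in any tracial ultraproduct of finite factors whose dimensions tend to infinity. Theorems \ref{mainA} and \ref{mainB} only need the case $\cP=\bC$.

\begin{fact}\label{popa}
Let $\cP\subseteq\cN\subseteq\cM$ be von Neumann subalgebras with separable preduals, with $\cP$ amenable. Then there is a diffuse abelian von Neumann subalgebra $Z\subseteq\cP'\cap\cM$ such that
$$E_\cP(y_0z_1y_1\cdots z_ky_k)=0$$
whenever $k\geq1$, the $z_i\in Z$ have trace zero, and the $y_i$ belong to $\cN\cap\ker E_\cP$, except that $y_0$ and $y_k$ may also equal $1$.
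\end{fact}

\begin{cor}\label{extension}
Let $A\subseteq\cA$ be a separable subalgebra on which $\tau$ is faithful, and suppose that $(A,B)$ is an expected pair with $B$ nuclear. Then the inclusion of $A$ extends to an embedding $\cS(A,B)\hookrightarrow\cA$.
\end{cor}

\begin{proof}
By Theorem \ref{lifting}, it suffices to extend $q|_A$ to an embedding into $\cM$. Identify $A$ with $q(A)$, and let $\cP\subseteq\cN$ be the weak closures of $B\subseteq A$ in $\cM$. Then $\cP$ is amenable because $B$ is nuclear, and $E_\cP|_A=E$ because $E$ preserves the trace. Take $Z$ as in Fact \ref{popa} and a self-adjoint $z\in Z$ with distribution $\mu$.

The case $k=1$ of Fact \ref{popa} shows that $E_\cP(f(z))=\int f\,d\mu$ for $f\in C[-2,2]$. Thus the homomorphism $b\otimes f\mapsto bf(z)$ intertwines the faithful expectation $\id\otimes\mu$ with $E_\cP$, and so it is injective. The kernel of $\id\otimes\mu$ is the closed span of the tensors $b\otimes f$ with $\int f\,d\mu=0$. Since $\ker E$ is a $B$-bimodule, Fact \ref{popa} implies that $E_\cP$ vanishes on alternating products of centered elements of $A$ and $C^*(B,z)$.

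These products, together with $B$, span a dense subspace of $C^*(A,z)$. Hence $E_\cP$ restricts to a faithful conditional expectation of $C^*(A,z)$ onto $B$. By the characterization of reduced free products, there is a trace-preserving isomorphism $\cS(A,B)\cong C^*(A,z)$ fixing $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainC}]
Take $A_n=A$ for all $n$, so that $\cA=A^\cU$. Given finite tuples from $A$ and $\cS(A,B)$, there is a separable $A'$ with $B\subseteq A'\subseteq A$ such that the first tuple lies in $A'$ and the second lies in $C^*(A',s)\cong\cS(A',B)$. By Corollary \ref{extension}, the diagonal embedding of $A'$ extends to an embedding $\cS(A',B)\hookrightarrow A^\cU$. Lemma \ref{test} shows that $A\subseteq\cS(A,B)$ is existential. By \eqref{double}, so is $A\subseteq A*_BA$.
\end{proof}

\subsection{Selflessness}

\begin{proof}[Proof of Theorem \ref{mainA}]
One direction is Theorem \ref{robert}(2). The other is Theorem \ref{mainC} with $B=\bC$.
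\end{proof}

A selfless algebra is necessarily infinite-dimensional. Combining Theorem \ref{mainA} with Theorem \ref{robert} and Ozawa's result on purely infinite algebras, we thus obtain a complete list of the selfless algebras with a faithful state. (See also \cite{Gould} for the dichotomy.)

\begin{cor}
Let $\rho$ be a faithful state on a C*-algebra $A$. Then $(A,\rho)$ is selfless if and only if one of the following holds:
\begin{enumerate}
\item $A$ is simple and purely infinite.
\item $A$ is infinite-dimensional, $\rho$ is a trace, and $A$ has strict comparison with respect to $\rho$.
\end{enumerate}
\end{cor}

\begin{remark}
Theorems \ref{mainA} and \ref{robert} also show that strict comparison with respect to a faithful trace implies stable rank one. This recovers the monotracial case of a theorem of Lin \cite{Lin}.
\end{remark}

\subsection{II$_1$ factors as C*-algebras}

\begin{proof}[Proof of Theorem \ref{mainB}]
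By Theorem \ref{mainA}, we need only recall why a II$_1$ factor $\cN$ has strict comparison. For positive $a\in M_k(\cN)$, the number $d_\tau(a)$ is the trace of the support projection $p$ of $a$. If $d_\tau(a)<d_\tau(b)$, then for some $\delta>0$ the spectral projection $p'$ of $b$ for $[\delta,\infty)$ has larger trace than $p$. Comparison of projections gives $a\precsim p\precsim p'\precsim b$.
\end{proof}

Since unitaries in a norm ultrapower lift to sequences of unitaries, Corollary \ref{extension} also gives the following operator norm version of Popa's theorem.

\begin{cor}
Let $\cN$ be a II$_1$ factor and let $u$ be the canonical generator of $L(\bZ)$ in $\cN*L(\bZ)$. For all $*$-polynomials $P_1,\ldots,P_k$ with coefficients in $\cN$ and all $\epsilon>0$, there is a unitary $w\in\cN$ such that, for each $i$,
$$\big|\,\|P_i(w)\|-\|P_i(u)\|\,\big|<\epsilon\qquad\text{and}\qquad|\tau(P_i(w))-\tau(P_i(u))|<\epsilon.$$
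\end{cor}

\section{Some further observations}

\subsection{Free groups and matrix ultraproducts}

Convention \ref{setting} allows $A_n=M_{k_n}(\bC)$ with $k_n\to\infty$. In that case, embeddings into $\cM$ correspond to matrix models that converge in distribution along $\cU$, while embeddings into $\cA$ correspond to models that converge strongly. For free groups, every model of the first kind is asymptotically equal in $2$-norm to one of the second kind:

\begin{prop}\label{freegroup}
For every $m\geq1$, every embedding $j:C^*_r(\F_m)\to\cM$ lifts to an embedding into $\cA$.
\end{prop}

\begin{proof}
Let $u_1,\ldots,u_m$ be the images under $j$ of the free generators. The function $g$ from Section 2 restricts to a Borel bijection from $[-2,2)$ onto the circle. Thus the elements $z_i:=g^{-1}(u_i)$ of $\cM$ are free semicirculars with $g(z_i)=u_i$.

Set $C_0:=\bC$. Suppose that $q$ maps $C_{i-1}\subseteq\cA$ isomorphically onto $C^*(1,z_1,\ldots,z_{i-1})$. Then $\tau$ is faithful on $C_{i-1}$, and $C^*(1,z_1,\ldots,z_i)\cong\cS(C_{i-1},\bC)$. Theorem \ref{lifting} gives $C_i\subseteq\cA$ that is mapped isomorphically onto $C^*(1,z_1,\ldots,z_i)$. The desired lift is $(q|_{C_m})^{-1}\circ j$.
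\end{proof}

The regular representations of suitable finite quotients of $\F_m$ provide such a $j$. We therefore recover, without random matrices, the theorem of Haagerup and Thorbj\o rnsen \cite{HT} that $C^*_r(\F_m)$ embeds into a norm ultraproduct of matrix algebras. We do not recover their stronger assertion that independent Gaussian matrices converge strongly without any correction.

Amalgamation gives a permanence property.

\begin{prop}
Let $\Gamma$ be a countable group and let $\Lambda\leq\Gamma$ be amenable. Then every embedding of $C^*_r(\Gamma)$, with its canonical trace, into $\cA$ extends to an embedding of $C^*_r(\Gamma*_\Lambda(\Lambda\times\bZ))$, and also to an embedding of $C^*_r(\Gamma*_\Lambda\Gamma)$.
\end{prop}

\begin{proof}
The algebras $A:=C^*_r(\Gamma)$ and $B:=C^*_r(\Lambda)$ form an expected pair with $B$ nuclear. The two algebras in the statement are the subalgebras $C^*(A,u)$ and $C^*(A,uAu^*)$ of $\cS(A,B)$. Now apply Corollary \ref{extension}.
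\end{proof}

For comparison, strongly convergent models for limit groups were constructed in \cite{LM}, and amalgams of the above form over subgroups that are closed in the profinite topology are treated in \cite{GKMP}. Those papers also produce genuine finite-dimensional representations, which our method does not.

\subsection{The role of nuclearity}

The nuclearity assumption cannot simply be deleted from Theorem \ref{mainC}. Take $A=B=C^*_r(\F_2)$, which has strict comparison by \cite{AGKP}. Then $\cS(A,B)=A\otimes C[-2,2]$. If $A$ were existential in this algebra, then $L(\F_2)$ would have property Gamma, which it does not.

This obstruction is already visible at the level of von Neumann algebras. We used nuclearity twice, once to apply Fact \ref{popa} and once in Proposition \ref{findv}, and we do not know whether the second use is essential.

\begin{question}
Let $(A,B)$ be an expected pair such that $A$ has strict comparison with respect to its trace. Suppose that $A\subseteq\cS(A,B)$ induces an existential embedding of tracial von Neumann algebras. Must $A\subseteq\cS(A,B)$ itself be existential?
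\end{question}

\end{document}
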